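\documentclass[11pt,reqno]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newcommand{\F}{\mathbb F_p}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\Ver}{\mathcal V}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\coker}{\operatorname{coker}}
\begin{document}
\title{Nontriviality of homotopy groups of spheres in all large stems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $\pi_{n+k}(S^n)\ne0$ for all $n\ge2$ once $k$ exceeds a constant independent of $n$. Thus the table of homotopy groups of spheres has only finitely many zeros. The torsion subgroup has order at least $\exp(ck^{1/5})$, uniformly in $n$. In odd stems, this many elements of the stable cokernel of $J$ already exist on $S^5$. For the two-sphere, it follows that the quotient of Brunnian cycles by Brunnian boundaries has exponent two for only finitely many numbers of strands.
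\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns how small an individual homotopy group of a sphere can be. Our starting point is the description of $\pi_n(S^2)$ by braids.

Berrick, Cohen, Wong, and Wu \cite{BCWW} identify $\pi_n(S^2)$ with a quotient $\mathrm Z_n/\mathrm{Bd}_n$ of two groups of Brunnian braids. Alekseev, Ionin, and Mikhailov \cite{AIM} show that the automorphisms of the pure braid group act on this quotient. They conjecture that the image of the action is $\{\pm\mathrm{id}\}$, in which case it is trivial exactly when $\pi_n(S^2)$ has exponent two. To decide how often this happens, one needs information on every single group.

Results of this kind are known for the smallest spheres. The groups $\pi_{n+k}(S^n)$ are nonzero for all $k\ge0$ if $n=4$ (Curtis \cite{Cu}), if $n=5$ (Mahowald \cite{Ma} and Mori \cite{Mo}), and if $n=2,3$ (Ivanov, Mikhailov, and Wu \cite{IMW}; see also Gray \cite{Gr}). For $n\ge6$ there are zeros, since $\pi_{n+4}(S^n)=0$. In the stable range, the question is tied to the existence of exotic spheres \cite{WX,BHHM}. The results in \cite{BHHM} rest on periodic families at small primes and cover certain residue classes of $k$. We treat all spheres and all large stems at once.

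\begin{theorem}\label{T1}
There are constants $c>0$ and $k_*$ with the following property. For all $k\ge k_*$ and all $n\ge2$, the group $\pi_{n+k}(S^n)$ has an element of order $p$ for at least $ck^{1/5}/\log k$ primes $p\ge ck^{1/5}$. In particular, only finitely many of the groups $\pi_{n+k}(S^n)$ with $2\le n\le k+2$ vanish.
\end{theorem}

Part of the uniformity in $n$ comes from the fact that many stable classes desuspend very far. Let $\coker J_k$ be the quotient of the stable stem $\pi_k^s$ by the image of $J$.

\begin{theorem}\label{T2}
There is $c>0$ such that for all large odd $k$, the image of $\pi_{5+k}(S^5)$ in $\coker J_k$ has odd part of order at least $\exp(ck^{1/5})$. For all large even $k$, the same holds for $\pi_{n+k}(S^n)$ whenever $n\ge k^{3/5}/c$.
\end{theorem}

\begin{corollary}
For all large $n$, the exponent of $\mathrm Z_n/\mathrm{Bd}_n\cong\pi_n(S^2)$ is at least $\exp(cn^{1/5})$ for some fixed $c>0$. Moreover, every sphere of sufficiently large dimension has an exotic smooth structure.
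\end{corollary}

The second assertion follows from Theorem~\ref{T2} because homotopy $k$-spheres map onto the odd part of $\coker J_k$ \cite{KM}.

We choose the prime after the stem, with $p$ of size $k^{1/5}$. At each large prime, we construct a five-parameter family of nonzero products of Adams--Novikov filtration less than $2p-1$. The parameters control the five digits of the stem in base $p$. An equidistribution argument supplies primes for which a given $k$ has the required digits.

The tools are the Greek letter construction \cite{MRW}, filtrations of the cobar complex in the manner of May and Ravenel \cite{Ra}, synthetic spectra \cite{Ps}, and Toda's work on the double suspension \cite{To62,ToI,ToIII}. The differential in Lemma~\ref{low} is an analogue of one studied by Mahowald, Ravenel, and Shick \cite{MRS}.

\section{Preliminaries}

Throughout, $p$ is a sufficiently large prime, $q=2p-2$, and everything is $p$-local. The symbol $\doteq$ denotes equality up to a unit. Constants in $O(\cdot)$ are absolute. We write $|\xi|$ for the stem of $\xi$, and refer to \cite{Ra} for standard facts on $BP$.

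\subsection{The Adams--Novikov spectral sequence}

Put $v=v_2$, $w=v_3$, $u=v_4$, and $I_2=(p,v_1)$. Let $V$ be the Smith--Toda complex with $BP_*V=BP_*/I_2$. The class $v$ lies in $\pi_*V$. Let $W$ be the cofiber of $v^p$ on $V$.

\begin{lemma}
For large $p$, one can choose $V\to W$ to be a map of homotopy commutative and associative ring spectra.
\end{lemma}
\begin{proof}
Ring structures of this kind go back to Oka \cite{Ok}. We argue with varying primes, as in \cite{BSS} (compare \cite{OA}). Suppose that the statement fails for infinitely many primes, and take a nonprincipal ultrafilter on them. Form the Ind-completion of the ultraproduct of the categories of finite $p$-local spectra. In it, every positive integer is invertible.

If $L$ is a sequence of even-dimensional spheres, the free commutative algebra $\Sym L$ is therefore $\bigoplus_{j\ge0}L^{\otimes j}$. For a commutative algebra $R$ and a map $L\to R$, the commutative algebra $R\otimes_{\Sym L}\mathbf 1$ is then the cofiber of $L\otimes R\to R$. Apply this successively to $p$, $v_1$, and $v^p$. The finitely many resulting maps and identities in the homotopy category descend to a set of primes in the ultrafilter, a contradiction.
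\end{proof}

Denote by $E^{\sigma,t}(X)$ the Adams--Novikov $E_2$-term of $X$. For our spectra it vanishes unless $q\mid t$, and we call $t/q$ the \emph{reduced degree}. The possible differentials are $d_{\kappa q+1}$, which raise the reduced degree by $\kappa$. In particular, \emph{a nonzero permanent cycle with $\sigma\le q$ detects a nonzero homotopy class}.

Let $\delta_0,\delta_1,\delta_2$ be the connecting homomorphisms for multiplication by $p$ on $BP_*$, by $v_1$ on $BP_*/p$, and by $v^p$ on $BP_*/I_2$. By the geometric boundary theorem \cite[2.3.4]{Ra}, they are compatible with the boundary maps of the corresponding cofiber sequences. Put $D=\delta_0\delta_1$ and $\beta_i=D(v^i)$. Let $\rho$ denote reduction from the sphere to $V$ or to $W$.

\subsection{Cobar cochains}

Let $C(V)$ and $C(W)$ be the cobar complexes. Juxtaposition denotes the cup product. Put $h_{ij}=t_{j-i}^{p^i}$ for $0\le i<j$. Below we define $2$-cochains $b_{ij}$ for $1\le i<j$, and abbreviate
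\[
x=b_{12},\qquad y=b_{23},\qquad z=b_{13},\qquad f=b_{34}.
\]
In the usual notation, these are $b_{1,0},b_{1,1},b_{2,0},b_{1,2}$ up to sign. Both $h_{ij}$ and $b_{ij}$ have reduced degree $p^i+\dots+p^{j-1}$.

By \cite[\S4.3]{Ra}, the cochains $v$ and $h_{i,i+1}$ are cocycles, and in $C(V)$ we have
\begin{gather*}
dw=vh_{23}-v^ph_{01},\qquad dh_{i,i+2}=-h_{i,i+1}h_{i+1,i+2},\\
dh_{03}=-h_{01}h_{13}-h_{02}h_{23}\pm vy.
\end{gather*}
In $C(W)$ we have, in addition,
\begin{gather*}
du=vh_{24}+wh_{34}-w^ph_{01},\qquad dh_{14}=-h_{12}h_{24}-h_{13}h_{34},\\
dh_{04}=-h_{01}h_{14}-h_{02}h_{24}-h_{03}h_{34}\pm vb_{24}\pm wf.
\end{gather*}

To define $b_{ij}$, apply Witt vectors of length two to the cosimplicial ring underlying the cobar complex. Let $[\cdot]$ be the Teichm\"uller lift and $\Ver$ the Verschiebung, so that $[a]\Ver(b)=\Ver(a^pb)$. Set
\begin{align*}
\Ver(b_{i+1,i+2})&=d[h_{i,i+1}],\\
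\Ver(b_{i+1,i+3})&=d[h_{i,i+2}]+[h_{i,i+1}][h_{i+1,i+2}],\\
\Ver(b_{14})&=d[h_{03}]+[h_{01}][h_{13}]+[h_{02}][h_{23}]\mp[v][y],\\
\Ver(\varphi)&=d[w]-[v][h_{23}]+[v]^p[h_{01}].
\end{align*}
The last line defines a $1$-cochain $\varphi$ of the same degree as $w^p$. Applying $d$, we find that $x,y,f$ are cocycles and that
\begin{gather}
dz=xh_{23}-h_{12}y,\qquad db_{24}=yh_{34}-h_{23}f,\qquad d\varphi=-v^pf+v^{p^2}x,\label{dz}\\
db_{14}=zh_{34}+xh_{24}-h_{12}b_{24}-h_{13}f\quad\text{in }C(W).\label{db}
\end{gather}
Thus $\varphi$ and $w^p$ are cocycles of $C(W)$, and $\delta_2\varphi$ reduces to $-f$ in $E(W)$. We have $\rho\beta_1\doteq x$, and $h_{01}$ detects $\alpha_1$. Toda's differential \cite[4.4.22]{Ra} gives
\begin{equation}\label{Toda}
d_{2p-1}(y)\doteq h_{01}x^p .
\end{equation}

We need a few more cochains. Put $\bar t_2=t_2-t_1^{p+1}$, so that $d\bar t_2=h_{12}h_{01}$, and let
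\[
\zeta=vh_{13}-h_{12}w+v^p\bar t_2,\qquad g=h_{01}\bar t_2-h_{02}h_{01},\qquad \theta=vh_{03}-h_{02}w .
\]
Direct substitution shows that $\zeta$ and $g$ are cocycles of $C(V)$ and that
\begin{equation}\label{theta}
d\theta=\pm v^2y-h_{01}\zeta+v^pg .
\end{equation}
By \eqref{dz} and \eqref{theta}, for a suitable sign,
\[
B=v^2z-vxw\pm(h_{12}\theta-\bar t_2\zeta)
\]
is a cocycle of $C(W)$. Finally, in $C(W)$,
\begin{equation}\label{H}
d\chi=-\zeta h_{34},\qquad\text{where }\chi=vh_{14}-h_{12}u+w^p\bar t_2 .
\end{equation}

\subsection{Passing from $V$ to the sphere}

Put $\omega=\rho\beta_2-2v\rho\beta_1\in E^2(V)$. For $F\in E(V)$, let
\[
\Xi(F)=2\beta_1D(vF)-\beta_2D(F)\in E(S^0).
\]
The same formula defines a natural map $\Xi\colon\pi_*(V\wedge X)\to\pi_*X$.

\begin{lemma}\label{Xi}
The class $\omega$ is represented by $t_2\otimes t_1^p-t_1^p\otimes t_2$ plus a cochain in $t_1$ alone. Moreover,
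\[
\omega^2=0,\qquad \omega\,\rho\,\Xi(F)\doteq\omega x^2F,\qquad
\omega\,\rho\beta_i\doteq\omega v^{i-1}x\quad(1\le i<p).
\]
\end{lemma}
\begin{proof}
Lift $F$ to an integral cochain. Write $dv=pa+v_1b$ and $dF=pa'+v_1b'$. Modulo $I_2$, we have $b=t_1^p$, and $a$ is $t_2$ plus a multiple of $t_1^{p+1}$. The class $D(F)$ is represented by $db'/p$. Since $\eta_Rv_1=v_1+pt_1$, we obtain
\[
\rho D(vF)=\rho\beta_1\cdot F+v\,\rho D(F)+\langle F\rangle,\qquad
\langle F\rangle=ab'-ba'-(t_1b)b',
\]
where $t_1b$ is the product in $BP_*BP$. In particular, $\omega=\langle v\rangle$ has the stated form.

Let $Q=I_2/I_2^2$, a comodule free of rank two over $BP_*/I_2$. Let $\partial$ be the connecting map from $E(V)$ to the cohomology of $Q$. The formula for $\langle F\rangle$ says that it is the image of $\partial v\cup\partial F$ under $Q\otimes Q\to\Lambda^2Q$, where $\Lambda^2Q$ is a shift of $BP_*/I_2$. Since $\partial v$ has odd degree, its third cup power lies in the cohomology of the summand $\Lambda^3Q=0$ of $Q^{\otimes3}$. Hence $\omega\langle F\rangle=0$ for all $F$. The three identities follow.
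\end{proof}

\section{Permanent cycles for $W$}

We fix an integer $N$ that is large compared with the implied constants in this section. It does not depend on $p$. The aim of the section is the following result.

\begin{proposition}\label{perm}
The classes $B$, $v^2(vx)^Nw^p$, and $v^2(vx)^N\varphi$ in $E(W)$ are permanent cycles.
\end{proposition}

Firstly, we bound the groups in which the obstructions lie. We work in reduced degrees less than $p^4$ for $W$, and less than $p^3$ for $V$. Filter the cobar complex multiplicatively by giving $t_1,t_2,t_2^p$ weight $1$, $t_1^p$ weight $0$, and $v,t_3$ weight $10$. Give $w$ a weight so large that its exponent dominates all these contributions. Give $u$ and $t_4$ still larger weights.

In the associated graded, $v,w,u$ are invariant and $t_1^p=t_2^p=0$. There are new generators for the former elements $t_1^p$ and $t_2^p$; call the first one $T$. The only nonprimitive terms of the coproduct are $t_1\otimes T$ in $\Delta t_2$ and $\pm vy$ in $\Delta t_3$. Thus $t_1,t_2,T$ define the group scheme $\boldsymbol\alpha_p^2\rtimes\Ga$, and $h_{03}$ cones off the class $vy$.

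We apply the Cartan--Eilenberg spectral sequences for $\boldsymbol\alpha_p^2$ and then for the Frobenius kernel $\boldsymbol\alpha_p\subset\Ga$. We have $H^*(\boldsymbol\alpha_p^2)=\Lambda(h_{01},h_{02})\otimes\F[x,z]$. The Frobenius kernel acts trivially on $\F[x,z]$, and $H^*(\boldsymbol\alpha_p;\Lambda(h_{01},h_{02}))=\mathcal A\otimes\F[y]$, where $\mathcal A$ has basis
\begin{equation}\label{A}
1,\quad h_{01},\quad h_{12},\quad h_{01}h_{02},\quad h_{12}h_{02},\quad h_{01}h_{12}h_{02}.
\end{equation}
The quotient $\Ga/\boldsymbol\alpha_p\cong\Ga$ acts on $\F[x,z]$ by $z\mapsto z+T^px$.

Consequently, the cohomology of the associated graded is a subquotient of the span of the monomials
\begin{equation}\label{page}
\eta\,v^iy^b\,w^r\,\gamma,\qquad \gamma\in H^j(\Ga;\F[x,z]_d),
\end{equation}
and of their products with generators of reduced degree at least $p^3+p^2$. Here $\eta$ is an element of \eqref{A}, possibly multiplied by $h_{13}$ and by $h_{03}$. Because $vy$ is coned off, the following hold:
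\begin{itemize}
\item if $h_{03}$ does not occur, then $i=0$ or $b=0$;
\item $h_{03}$ occurs only for $W$, and then $i=p-1$.
\end{itemize}
We say that a bidegree is \emph{bounded by} the monomials lying in it.

The class $\gamma$ has cohomological degree $2d+j$ and reduced degree $dp+ep^2$, where $e$ is its degree in $z$ and $T^p$. Identify $\F[x,z]_d$ with the polynomials of degree at most $d$ in the cofree comodule $\F[z/x]$. We see that $\gamma=x^d$ and $e=0$ if $j=0$, while
\begin{equation}\label{ed}
e>d+p\lfloor(j-1)/2\rfloor\qquad\text{if }j\ge1 .
\end{equation}

Let $m(\eta)$ be the sum of $3,-1,1,-1$ over those of $h_{01},h_{12},h_{02},h_{13}$, respectively, that occur in $\eta$. Its values on \eqref{A} are $0,3,-1,4,0,3$. Therefore, for $\eta$ without $h_{03}$, \emph{the value $1$ never occurs, and the value $2$ occurs only for $h_{01}h_{13}$ and $h_{01}h_{12}h_{02}h_{13}$.}

\begin{lemma}\label{bound}
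\textup{(a)} For $V$ or $W$, let the reduced degree be $p^2+T_1p+T_0$ with $0\le T_0,T_1\le10$, and let $\sigma\ge2p-10$. This bidegree is bounded by monomials $\eta v^ix^d$ with $\eta$ in \eqref{A} and
\[
m(\eta)=\sigma-2p-2(T_1-T_0).
\]

\textup{(b)} For $W$, let the reduced degree be $p^3+T_2p^2+T_1p+T_0$ with $T_2\in\{0,1\}$. Let $\kappa\in\{1,2\}$, and suppose that $T_0-N$, $T_1-2N$, and $\sigma-2\kappa p-2N$ lie in $[-5,5]$. This bidegree is bounded by monomials $\eta v^iw^rx^d$, at most one for each $\eta$, where $\eta$ does not contain $h_{03}$ and
\[
m(\eta)=\sigma-2\kappa p-2(T_1-T_0)+2 .
\]
Here $r=p+T_2-\kappa-1$ if $h_{13}$ is absent, and $r$ is one less if it is present.
\end{lemma}
\begin{proof}
Let $\eta$ have length $\ell$ and reduced degree $n_0+n_1p+n_2p^2$, with the $n_j$ bounded. In the absence of $h_{03}$, we have $m(\eta)=\ell+2(n_0-n_1)$.

In (a), a factor of reduced degree at least $p^2$ would force $\sigma=O(1)$. Thus $\sigma=2d+\ell$ and $i=O(1)$. Comparing digits gives $i+n_0=T_0$ and $i+d+n_1=p+T_1$, as required.

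In (b), a generator of reduced degree at least $p^3+p^2$ would force $\sigma=O(N)$. For a monomial \eqref{page}, comparison of digits gives carries $c_0,c_1$ with
\begin{align*}
i+r+n_0&=T_0+c_0p,\\
i+r+d+n_1+c_0&=T_1+c_1p,\\
r+b+e+n_2+c_1&=p+T_2 .
\end{align*}
Hence $r,b,e\le p+1$ and $c_0\in\{0,1\}$, and $j\le4$ by \eqref{ed}. Put $d_1=c_1-c_0$. Then
\[
d=d_1p+T_1-T_0+n_0-n_1-c_0=d_1p+N+O(1).
\]
From $\sigma=2d+2b+j+\ell$ we get $d_1p+b=\kappa p+O(1)$.

If $d_1=\kappa-1$, then $b=p+O(1)$ and $r=O(1)$. Since $i<p$, this gives $i=N+O(1)$, which is not allowed for $b>0$.

So $d_1=\kappa$ and $d>p+1$. By \eqref{ed}, $j=e=0$. Next, $b=O(1)$, $r=p+O(1)$, $c_0=1$, and $i=N+O(1)$. Therefore $b=0$ and $h_{03}$ is absent. The displayed equations now give the result.
\end{proof}

Secondly, we treat the low degrees. We use the usual vanishing bound: $E^{\sigma,t}=0$ for $\sigma>2t/(pq)+3$. It shows that $v,x,g,\omega$ are permanent cycles, and that only $d_{2p-1}$ can be nonzero on $\zeta$ and $B$. Let $C\alpha_1=S^0\cup_{\alpha_1}e^q$.

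\begin{lemma}\label{low}
We have $d_{2p-1}(\zeta)\doteq v^2x^p$ in $E(V)$. The class $B\in E(W)$ is a permanent cycle. There is a permanent cycle $\tilde B\in E^2(V\wedge C\alpha_1)$ whose image in $E(W\wedge C\alpha_1)$ is $B$ on the bottom cell.
\end{lemma}
\begin{proof}
The classes $h_{01}v^2x^p$ and $h_{01}\omega vx^{p-1}$ are linearly independent. Indeed, their leading monomials are distinct and have $m=3$. By Lemma~\ref{bound}(a), the preceding bidegree, with $m=2$, is empty. The same lemma then shows that the target of $d_{2p-1}(\zeta)$ has basis $v^2x^p$, $\omega vx^{p-1}$. By \eqref{Toda} and \eqref{theta}, we have $h_{01}d_{2p-1}(\zeta)\doteq h_{01}v^2x^p$. This proves the first assertion.

The reduced degree of $B$ is $p^2+3p+2$. The target of $d_{2p-1}(B)$ has $m=1$, so it vanishes, for $V$ as well as for $W$.

The class $\delta_2B$ has bidegree $(3,(2p+2)q)$. By \eqref{page}, this group is spanned by $h_{01}vx$ and $h_{01}\omega$. So $\delta_2B=h_{01}\zeta_0$ for a permanent cycle $\zeta_0$. Choose a lift of $B$ to $C(V)$ with coboundary $v^ph_{01}\zeta_0$. Together with $\pm v^p\zeta_0$ on the top cell, it defines $\tilde B$. The differential of $\tilde B$ vanishes on the top cell. Hence it comes from the group for $V$ that was just shown to be zero.
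\end{proof}

Thirdly, we show that the first differential vanishes on the two remaining classes.

\begin{lemma}\label{first}
We have $d_{2p-1}((vx)^Nw^p)=0$ and $d_{2p-1}((vx)^N\varphi)=0$.
\end{lemma}
\begin{proof}
Both targets have $(T_2,T_1,T_0)=(1,2N+1,N+1)$ and $\kappa=1$. The first has $m=1$ and vanishes. The second, say $G$, has $m=2$, so $\dim G\le2$. Since $d_{2p-1}^2=0$, it suffices to show that $d_{2p-1}$ is injective on $G$.

The monomial $v^{N+2}w^{p-2}x^{p+N-2}$ is a cocycle in the associated graded, with $(T_2,T_1,T_0)=(0,2N-1,N)$ and $\sigma=2p+2N-4$. The next bidegree has $m=1$. Hence the monomial is the leading term of a cocycle $Y$. The target of $d_{2p-1}(Y)$ has $\kappa=2$ and again $m=1$. So $d_{2p-1}(Y)=0$.

The classes $yvxY$ and $y\omega Y$ lie in $G$. By \eqref{Toda}, their differentials are unit multiples of $h_{01}vx^{p+1}Y$ and $h_{01}\omega x^pY$. Since $\omega^2=0$, these are linearly independent provided that $h_{01}\omega vx^{p+1}Y\ne0$.

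The leading monomial of this last class is one of those in \eqref{page}, with $w$-exponent $p-2$. The preceding bidegree has $(T_2,T_1,T_0)=(1,2N+3,N+3)$, $\kappa=2$, and $m=2$. Its monomials have $w$-exponent $p-3$. No differential in the auxiliary spectral sequences raises the exponent of $w$, so the class is nonzero. Thus our two classes form a basis of $G$ on which $d_{2p-1}$ is injective.
\end{proof}

Finally, we remove all longer differentials at once.

\begin{proof}[Proof of Proposition~\ref{perm}]
We use $BP$-synthetic spectra \cite{Ps}, \cite[\S9]{BHS}. For finite $X$, the object $\nu X$ is $\tau$-complete, and $\nu X/\tau$ has homotopy $E(X)$. The $\tau$-Bockstein spectral sequence is the Adams--Novikov spectral sequence. We grade by stem and filtration, so that $\tau$ lowers filtration by one.

Let $\tilde x\in\pi_{**}\nu S^0$ lift $\beta_1$. By Lemma~\ref{low}, some lift of $v^2x^p$ to $\nu V$ is killed by $\tau^q$. By the vanishing bound, $E(V)$ is zero in higher filtrations of this stem, so the lift is unique. Hence
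\begin{equation}\label{nil}
\tau^qv^2\tilde x^p=0\quad\text{in }\pi_{**}\nu V .
\end{equation}

Let $F$ be either class in Lemma~\ref{first}, and let $\sigma\ge2N$ be its filtration. Denote by $\delta$ the boundary map from $\nu W/\tau$ to $\nu W$. By that lemma and sparseness, $\delta F=\tau^{2q-1}o$, where $o$ has stem $|F|-1$ and filtration $\sigma+2q+1$.

We claim that $o$ is divisible by $\tilde x^p$. The homotopy of $\nu W/(\tilde x^p,\tau)$ is the cohomology of the cone of $x^p$ on $C(W)$. By the May spectral sequence, it is a subquotient of
\[
\F[v_2,v_3,\dots]/(v_2^p)\otimes\Lambda(h_{ij})\otimes\F[b_{ij}]/(x^p).
\]
Apart from $x,h_{01},h_{12},h_{02}$, every generator of positive filtration has reduced degree at least $p^2$. So in reduced degree $\bar t$, the filtration is at most $2p+1+2\bar t/p^2$. The groups relevant to $o$ have filtration $\sigma+\kappa q+1$ with $\kappa\ge2$, and $\bar t<p^3+2p^2+\kappa$. They violate this inequality because $\sigma\ge2N$. By $\tau$-completeness, $o$ maps to zero in $\nu W/\tilde x^p$. The claim is proved.

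Now \eqref{nil} gives $\delta(v^2F)=\tau^{2q-1}v^2o=0$. Hence $v^2F$ is a permanent cycle.
\end{proof}

\section{A nontrivial product in $E(W)$}

\begin{proposition}\label{detect}
There is an absolute constant $c_0$ with the following property. Let $I,A,C,M,S$ be nonnegative integers with
\[
I\ge M+c_0,\qquad C\ge S+c_0,\qquad I+A+C+M+S\le p/20 .
\]
Then $\Pi=h_{01}\,\omega\,\varphi\,v^Ix^AB^Cf^Mw^{pS}$ is nonzero in $E(W)$.
\end{proposition}
\begin{proof}
We use a different multiplicative filtration of $C(W)$, with weights
\[
\begin{array}{c|c|c|c|c|c}
t_1&t_2&t_2^p&v&w,\ t_3&u,\ t_4\\\hline
0&8p-1&8p-2&8p&8p+1&8p^2+6p+1
\end{array}
\]
Thus $x,y,f$ have weight $0$, the cochain $z$ has weight $8p^2-p$, the cochains $h_{24},b_{24}$ have weight $8p^2-2p$, and $w^p,h_{14},b_{14}$ have weight $8p^2+p$. In the associated graded, all $t_i$ are primitive and $v,w,u$ are invariant. In our range of degrees, the resulting spectral sequence has
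\[
E_1=\F[v,w,u]/(v^p)\otimes\Lambda(h_{ij}:0\le i<j\le4)\otimes\F[b_{ij}:1\le i<j\le4],
\]
and $d_r$ lowers weight by $r$. Up to units, the cochains $\varphi,B,\zeta,\chi,\omega,g$ have leading terms
\[
\bar\varphi=vw^{p-1}h_{23},\quad v^2z,\quad vh_{13},\quad vh_{14},\quad h_{12}h_{02},\quad h_{01}h_{02}.
\]
Put $J=I+2C$. The leading term of $\Pi$ is then $h_{01}h_{12}h_{02}\bar\varphi\,v^Jx^Az^Cf^Mw^{pS}$. We consider only the internal degree of $\Pi$, and cohomological degrees within $5$ of that of $\Pi$.

Firstly, we show that $v$ behaves as a unit. Assign multidegrees in $\mathbb Z^5$ as follows: $e_j-e_i$ to $h_{ij}$ and $b_{ij}$, $e_j-e_0$ to $v_j$, and $e_4-e_1$ to $w^p$. Powers of $w$ are written as $(w^p)^sw^r$ with $0\le r<p$. Multidegree $(m_0,\dots,m_4)$ corresponds to internal degree $2\sum m_jp^j$.

A monomial in our bidegrees contains at most $A+C+M+O(1)$ factors $b_{ij}$. It contains at most $M+S+O(1)$ factors $u$ and $w^p$. Hence its $m_0$ is $O(p)$, and its $|m_1|$ is less than $p/4$. Comparing digits, its $m_2$ is congruent to $J+A+O(1)$ modulo $p$. On the other hand, $m_2$ is the sum of the exponents of $v$ and $x$, minus those of $y$ and $b_{24}$, plus $O(1)$. So the exponent of $v$ lies between $I+C-M-O(1)$ and $p/4$. Thus we may compute $d_1$ as if $v$ were invertible.

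Secondly, we compute the spectral sequence. The nonzero values of $d_1$ on generators are
\[
d_1w\doteq vh_{23},\qquad d_1u\doteq vh_{24},\qquad d_1h_{03}\doteq vy,\qquad d_1h_{04}\doteq vb_{24}.
\]
The exponent of $u$ is less than $p-1$. Hence $E_2$ has a basis of monomials
\[
\eta\,v^ix^az^cf^mw^{ps}b_{14}^e,\qquad
\eta\in\Lambda(h_{01},h_{12},h_{02},h_{13},h_{14},h_{34},\bar\varphi).
\]
Give $\bar\varphi$ multidegree $e_4-e_1$. All coordinates of the multidegree of such a monomial are then less than $p/2$ in absolute value. So this multidegree equals that of $\Pi$. Together with the cohomological degree, this gives
\begin{equation}\label{exps}
(i,a,c,m,s)=(J,\,A,\,C-e/2,\,M-e/2,\,S-e/2)+O(1).
\end{equation}
In particular, $e\le2S+O(1)<p-1$, the exponent $c$ is at least $c_0-O(1)$, and $i\ge2c+3$.

Each of these monomials is therefore the leading term of a product of the cochains $b_{14},h_{02},\chi$ and the cocycles $v,x,f,w^p,B,\varphi,\zeta,h_{01},h_{12},h_{34}$. By \eqref{H}, the differential lowers the weight of $\chi$ by $8p^2-O(p)$. By \eqref{db}, the next differential is
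\[
d_{2p}b_{14}=zh_{34}.
\]
It removes all monomials containing $b_{14}$ or $h_{34}$, since $z$ also behaves as a unit. The one after it is
\[
d_{8p-1}h_{02}=-h_{01}h_{12}.
\]
We are left with the monomials having $e=0$ and $\eta\in\mathcal A\otimes\Lambda(h_{13},h_{14},\bar\varphi)$. The leading term of $\Pi$ is one of them.

Thirdly, we show that it is not hit later. The basis \eqref{A} is represented by the cocycles $1,h_{01},h_{12},g,\omega,h_{01}\omega$. So every remaining monomial is the leading term of a product of cocycles and at most one $\chi$. Any further differential thus lowers weight by at least $8p^2-O(p)$.

By \eqref{exps}, the exponents of a remaining monomial differ from those of $\Pi$ by $O(1)$. Hence its weight differs from that of $\Pi$ by $O(p)$ plus $8p^2$ times the difference in the number of factors $z,w^p,\bar\varphi,h_{14}$. This number is $m_3+m_4$ if $h_{13}$ is absent, as it is for $\Pi$, and one less otherwise. So no remaining monomial has weight exceeding that of $\Pi$ by more than $O(p)$. None of them can hit $\Pi$.
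\end{proof}

\section{Proof of Theorem \ref{T2}}

Firstly, we construct stable classes. Put $G_1=v^2(vx)^Nw^p$ and $G_3=v^2(vx)^N\varphi$. By Proposition~\ref{perm}, the classes
\[
\xi_1=\Xi\,\delta_2(G_3G_1),\qquad \xi_2=\Xi\,\delta_2(G_3B),\qquad \xi_3=\Xi\,\delta_2(G_3)
\]
are permanent cycles for the sphere. We use the same symbols for homotopy classes that they detect. The reduction of $\delta_2$ to $E(W)$ is a derivation, and $\varphi^2=0$. Hence Lemma~\ref{Xi} gives, with $U=v^{N+2}x^{N+2}f$,
\begin{equation}\label{xis}
\omega\varphi\,\rho\xi_1\doteq\omega\varphi\,UG_1,\qquad
\omega\varphi\,\rho\xi_2\doteq\omega\varphi\,UB,\qquad
\omega\varphi\,\rho\xi_3\doteq\omega\varphi\,U .
\end{equation}

Let $\mu=\beta_1^2\,\Xi(\tilde B)\in\pi_*(C\alpha_1)$. Let $\bar\alpha\colon\Sigma^{q-1}C\alpha_1\to S^0$ be \emph{any} extension of $\alpha_1$. It is zero in $BP$-homology, and the associated connecting map is multiplication by $h_{01}$ on the bottom cell. By naturality of $\Xi$ and Lemmas~\ref{Xi} and~\ref{low}, the class $\bar\alpha\mu$ is represented by an element with
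\begin{equation}\label{mu}
\omega\,\rho(\bar\alpha\mu)\doteq\omega h_{01}x^4B\quad\text{in }E(W).
\end{equation}

Consider the products
\[
P=\xi_3^m\,\xi_1^s\,\xi_2^c\,\beta_i\,\beta_1^a,\qquad m,a\ge1,\quad 1\le i<p .
\]
By \eqref{xis}, \eqref{mu}, and Lemma~\ref{Xi}, the class $\omega\varphi\,\rho(\bar\alpha\mu P)$ is a unit multiple of the class $\Pi$ of Proposition~\ref{detect}, with
\begin{gather*}
S=s,\qquad C=c+1,\qquad M=s+c+m,\\
I=i-1+(N+2)(M+S),\qquad A=a+5+(N+2)M+NS .
\end{gather*}
Put $J=I+2C$. The filtration of $\bar\alpha\mu P$ is $2(A+C+M)+1$. Its stem is $2H+2p-3$, where $H$ is half the stem of $v^Jx^Az^Cf^Mw^{pS}$:
\begin{equation}\label{digits}
H=(M+S)p^4+(C-M)p^3+(J+A)p^2-(A+C+S)p-(J+A+C+M).
\end{equation}

Fix a closed ball $\mathcal K$ inside the open set of real tuples $(J,A,C,M,S)$ defined by
\[
0<S<C,\qquad S+C<M,\qquad J,A>10NM,\qquad J+A<1/100 .
\]
Call an integer $H$ \emph{$p$-admissible} if it has the form \eqref{digits} for an integer tuple in $p\mathcal K$.

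\begin{proposition}\label{stable}
Let $H$ be $p$-admissible. There is a product $P$ with $|\bar\alpha\mu P|=2H+2p-3$, and there is one with $|P|=2H$. In both cases, $\bar\alpha\mu P$ has nonzero image in $\pi_*V$ for every choice of $\bar\alpha$. Neither $P$ nor $\bar\alpha\mu P$ lies in the image of $J$.
\end{proposition}
\begin{proof}
For the first product, solve the equations above for $a,i,s,c,m$. For the second, first add $(2,4,1,0,0)$ to the tuple. By the choice of $\mathcal K$, the exponents lie in the permitted ranges, Proposition~\ref{detect} applies, and the filtration is less than $q$. So $\rho(\bar\alpha\mu P)$ is a nonzero permanent cycle in $E(V)$ that cannot be hit. Hence $P$ and $\bar\alpha\mu P$ are nonzero and have filtration greater than one. Nonzero elements in the image of $J$ have filtration one.
\end{proof}

Secondly, we desuspend. We use the following classical facts \cite[Ch.~XIII]{To62}, \cite{ToI}. For odd $n\ge3$ and $j<(p-1)n$, the map $\pi_{n+j}(S^n)\to\pi_j^s$ is an isomorphism. The class $\beta_1$ desuspends to $S^{2p-1}$. The class $\alpha_1$ exists on $S^3$, and $\alpha_1\circ\alpha_1=0$ on $S^5$. For $n\ge3$, write $C_n=S^n\cup_{\alpha_1}e^{n+q}$.

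\begin{lemma}\label{desusp}
Each product $P$ desuspends to $S^n$ for every $n\ge2p^3+p^2$. The class $\mu P$ desuspends to $C_{2p+2}$. For a suitable $\bar\alpha$, the class $\bar\alpha\mu P$ desuspends to $S^5$.
\end{lemma}
\begin{proof}
We have $|\xi_3|=2p^3(p-1)+O(Np^2)$, so $\xi_3$ desuspends as stated. Its source then has dimension greater than $p^4$. The other factors of $P$ have stems less than $5p^4$, so they can be composed with it one after another.

Let $n=2p+1+2|\beta_1|$, an odd number close to $4p^2$. The stem $j$ of $\Xi(\tilde B)$ is $2p^3+O(p^2)$, which is less than $(p-1)n$. The projection of this class to the top cell of $C\alpha_1$ desuspends to $S^{n+q-1}$. Its composite with $\alpha_1$ on $S^n$ is stably zero, hence zero. A coextension gives an element of $\pi_{n+j}(C_n)$. Stably, it differs from $\Xi(\tilde B)$ by a class on the bottom cell, and that class also desuspends. So $\Xi(\tilde B)$ desuspends to $C_n$.

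Smashing $\beta_1^2$ on $S^{2p-1}$ with $C_3$ gives a map $C_{n+1}\to C_{2p+2}$. Thus $\mu$ desuspends to $C_{2p+2}$. Since $|\mu|>2p^3+p^2$, so does $\mu P$. Finally, $\alpha_1$ on $S^5$ extends over $C_{2p+2}$, because $\alpha_1\circ\alpha_1=0$ there.
\end{proof}

Thirdly, we choose the primes. The following lemma is proved in the Appendix.

\begin{lemma}\label{primes}
There is $c>0$ such that for all large integers $K$ and all integers $0\le L\le K^{3/4}$, at least $cK^{1/5}/\log K$ primes $p\in[cK^{1/5},K^{1/5}/c]$ have the property that $K-Lp$ is $p$-admissible.
\end{lemma}

For odd $k$, apply it to $H=(k+3)/2-p$. For each resulting prime, we get a class $\bar\alpha\mu P$ in stem $k$ that exists on $S^5$ and is nonzero in $\coker J_k$. For even $k$, apply it to $H=k/2$. We get classes $P$ that exist on $S^n$ for $n\ge3p^3$. In both cases, the product of the primes is at least $\exp(c'k^{1/5})$ for some $c'>0$. Theorem~\ref{T2} is proved.

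\section{Proof of Theorem \ref{T1}}

At an odd prime, the suspension $\pi_{2n-1+k}(S^{2n-1})\to\pi_{2n+k}(S^{2n})$ is split injective. Also, $\pi_{2+k}(S^2)\cong\pi_{3+(k-1)}(S^3)$. So it suffices to consider $S^{2n+1}$ with $n\ge1$. Its homotopy groups in positive stems are finite, and we only need to find nonzero $p$-local classes.

The previous section covers odd $k$ when $n\ge2$, and even $k$ when $n\ge k^{7/10}$. Two cases remain.

Firstly, let $k$ be odd and $n=1$. Toda proved the following \cite[Lemma~15.3(i)]{ToIII}; see also \cite[\S3]{IMW}. If $\gamma\in\pi_r(S^{2p-1})$ has order $p$, then some element of $\pi_{r+2}(S^3)$ has $p$th James--Hopf invariant $\doteq\Sigma^2\gamma$. Take $\gamma=\bar\alpha\mu P$. It is stably nonzero, and it is killed by $p$ because its last factor is $\beta_1$. We obtain a nonzero element of stem $2H+4p-5$ on $S^3$. It remains to apply Lemma~\ref{primes} to $H=(k+5)/2-2p$.

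Secondly, let $k$ be even and $n<k^{7/10}$. Here we use unstable classes. For $m\ge1$, the $p$th summand in Snaith's splitting of $\Omega^2S^{2m+1}$ is the Moore spectrum $M_m=S^{2mp-2}\cup_pe^{2mp-1}$. Let
\[
j_m\colon\pi_r(\Omega^2S^{2m+1})\to\pi_r(\Omega^2S^{2m+1},S^{2m-1})\to\pi_r^s(M_m)
\]
be induced by the James--Hopf map, and let $\iota$ denote the bottom cell of $M_m$. We recall two facts \cite{ToI,Th}.
\begin{enumerate}
\item For $m\ge2$ and $r\le2mp-2+q$, the second arrow is an isomorphism.
\item Let $\psi_m\in\pi_{2(m+1)p-3}(S^{2m+1})$ be the boundary of the relative class corresponding to $\iota\in\pi_*^s(M_{m+1})$. Then $j_m(\psi_m)\doteq(m+1)\,\iota\alpha_1$.
\end{enumerate}
The coefficient in (2) can be read off as follows. The James--Hopf maps for $\Omega^2S^{2m+1}$ and $\Omega^4S^{2m+3}$ are compatible \cite{CMT}. The $p$th summand of the latter space is a shift of the part of $B\Sigma_p$ with cells in dimensions $mq-1$ to $(m+1)q$. The class $j_m(\psi_m)$ is the attaching map of its third cell, and $P^1$ acts on $H^{mq-1}(B\Sigma_p;\F)$ with coefficient $-(m+1)$.

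Suppose that $p\nmid(n+1)(n+2)$. By (1), $\psi_n\circ\alpha_1$ is the boundary of the relative class corresponding to $\iota\alpha_1\in\pi_*^s(M_{n+1})$. By (2) for $m=n+1$, that class comes from an absolute one. So $\psi_n\circ\alpha_1=0$, and the adjoint of $\psi_n$ extends to
\[
\bar\psi\colon C_{2(n+1)p-5}\to\Omega^2S^{2n+1}.
\]

The James--Hopf map turns $\bar\psi$ into a stable map to $M_n$. By (2), its restriction to the bottom cell is a unit multiple of $\iota\alpha_1$. The group $\pi_{2q-1}$ of the mod $p$ Moore spectrum is generated by $\iota\alpha_2$. Hence the stable map is a unit multiple of $\iota\bar\alpha$ for some extension $\bar\alpha$ of $\alpha_1$.

Since $2(n+1)p-5\ge2p+2$, Lemma~\ref{desusp} lets us form $\bar\psi\circ\mu P$. We have
\[
j_n(\bar\psi\circ\mu P)\doteq\iota\,\bar\alpha\mu P .
\]
By Proposition~\ref{stable}, this is nonzero, since it remains nonzero in $\pi_*V$. We obtain a nonzero class on $S^{2n+1}$ in stem $2H+(n+1)q-2$.

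Apply Lemma~\ref{primes} to
\[
H=(k/2+n+2)-(n+1)p .
\]
The condition $p\nmid(n+1)(n+2)$ excludes only boundedly many of the resulting primes. No constant depends on $n$, and Theorem~\ref{T1} is proved.

\section{Closing remarks}

We have not estimated $k_*$. The primes that we use grow with $k$, so the method says nothing about a fixed prime. In particular, it does not address the conjecture of \cite{IMW} that $\pi_n(S^2)$ has $2$-torsion for all $n>10$. It also does not compute the action studied in \cite{AIM}. It shows that the case in which their conjecture predicts a trivial action occurs for only finitely many $n$.

Our family gives one class for each stem and each prime, and its extension over $C\alpha_1$ uses $S^5$ rather than $S^3$. This suggests the following.

\begin{question}
Does the minimal number of generators of $\pi_{n+k}(S^n)$ tend to infinity with $k$, uniformly in $n\ge2$? Is the map $\pi_{3+k}(S^3)\to\coker J_k$ nonzero for all large $k$?
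\end{question}

\appendix
\section{Proof of Lemma \ref{primes}}

Write \eqref{digits} as $H=\sum_{j=0}^4d_jp^j$. The linear map $(J,A,C,M,S)\mapsto(d_0,\dots,d_4)$ is injective. The image of $\mathbb Z^5$ is the lattice on which $d_0+d_2+d_3=-2M$ is even. Let $(\vartheta_0,\dots,\vartheta_4)$ be the image of the center of $\mathcal K$. Then $\vartheta_4>0$ and $|\vartheta_j|<1/4$.

Fix a small $\varepsilon>0$, put $X=(K/\vartheta_4)^{1/5}$, and consider primes $p\in[X,(1+\varepsilon)X]$. Let $H=K-Lp$, and let $H_j$ be the integer nearest to $H/p^j$. Put $d_j=H_j-pH_{j+1}$ for $j\le3$, and $d_4=H_4$. Then $H=\sum d_jp^j$. Since $LX=o(K)$, we have $d_4/p=\vartheta_4+O(\varepsilon)$.

Suppose that, modulo $2$, the number $H/p$ is within $\varepsilon$ of $K+L+\vartheta_0$, and $H/p^j$ is within $\varepsilon$ of $\vartheta_{j-1}$ for $j=2,3,4$. Then $d_j/p=\vartheta_j+O(\varepsilon)$ for all $j$, and
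\[
d_0+d_2+d_3\equiv H+H_1+H_2+H_4\equiv0\pmod2 .
\]
So $H$ is $p$-admissible. It therefore suffices to show that the points $(H/(2p^j))_{1\le j\le4}$ become equidistributed modulo $1$ as $K\to\infty$, uniformly in $L$.

By Weyl's criterion and the prime number theorem, it is enough to prove
\[
\sum_{X\le n\le(1+\varepsilon)X}\Lambda(n)\,e^{2\pi iF(n)}=o(X),\qquad
F(t)=\sum_{j=1}^4a_j\,\frac{K-Lt}{2t^j},
\]
for each fixed nonzero integer vector $(a_j)$. Here $\Lambda$ is the von Mangoldt function, and implied constants may depend on $(a_j)$ and $\mathcal K$.

Let $j$ be the least index with $a_j\ne0$. The term $a_jK/(2t^j)$ dominates the others in every derivative of fixed order, because $LX=o(K)$. Its size $\Phi=KX^{-j}$ satisfies $X\ll\Phi\ll X^4$.

We use van der Corput's estimate \cite[Theorem~2.9]{GK} in the following form. Suppose that $|G^{(r)}|\asymp\Psi Y^{-r}$ for $1\le r\le20$ on an interval contained in $[Y,2Y]$, and that $Y^{1/4}\ll\Psi\ll Y^{13}$. Then the sum of $e^{2\pi iG(l)}$ over the integers of this interval is $O(Y^{1-\delta})$ for some absolute $\delta>0$.

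Vaughan's identity \cite[\S13.4]{IK} reduces our sum, up to logarithmic factors, to sums over $n=ml$ of two types.

In the first type, $m\le X^{2/3}$ and the variable $l$ carries no arithmetic weight. The estimate applies to $G(l)=F(ml)$, with $Y\gg X^{1/3}$ and $\Psi=\Phi$.

In the second type, $m\asymp Z$ and $l\asymp Y$, with $X^{1/3}\ll Y,Z\ll X^{2/3}$. The Cauchy--Schwarz inequality leads to the phases $G(l)=F(m_1l)-F(m_2l)$. For $m_1\ne m_2$, the same term dominates, and the estimate applies with $\Psi=\Phi|m_1-m_2|/Z\gg X^{1/3}$. The diagonal $m_1=m_2$ contributes a saving of $Z^{-1/2}$.

Both types of sums are thus smaller than $X$ by a fixed power of $X$. The lemma is proved.

\end{document}
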